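# The two-dimensional Keller–Segel equation is well posed beyond blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the parabolic–elliptic Keller–Segel equation, on the plane or on a flat torus, has a unique global measure-valued continuation for every nonnegative integrable initial density. There is no restriction on the mass and no symmetry assumption. Outside finitely many times, the solution consists of a continuous density and finitely many point masses, which obey the point dynamics derived formally by Dolbeault and Schmeiser. It is the limit, for all times, of the cross-diffusion regularization, of nonlinear-diffusion and kernel regularizations, and of the stochastic particle system with an arbitrary vanishing cutoff. In particular, propagation of chaos holds after blow-up.

## 1. Introduction

Let $X$ be $\mathbb R^2$ or a flat two-dimensional torus, and let $\alpha\ge0$. We consider
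$$\partial_tn=\Delta n-\operatorname{div}(n\nabla S),\qquad -\Delta S+\alpha S=n+\delta\Delta n. \tag{1}$$
On the torus with $\alpha=0$, the mean of $n$ is subtracted in the second equation. For $\delta=0$ this is the Keller–Segel system, whose solutions can form Dirac masses in finite time when the mass exceeds $8\pi$.

Hittmeir and Jüngel [13] showed that any $\delta>0$ prevents blow-up. Bessemoulin-Chatard and Jüngel [2] constructed a convergent scheme for this model and observed peaks that form and then travel. This raises two questions. What is the limit $\delta\to0$ after the blow-up time? Is there a well-posed evolution that continues Keller–Segel solutions through their singularities?

### Previous results

* **Existence.** Poupaud [17], Dolbeault and Schmeiser [8], and Luckhaus, Sugiyama and Velázquez [16] obtained global measure solutions with defect measures, as subsequential limits of regularized problems. These works do not prove uniqueness, even for a fixed regularization. For radial continuation, see Biler [3].
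* **Point dynamics.** Velázquez [21] derived equations for the aggregates by matched asymptotics. He proved local well-posedness of his model for regular data [22]. Dolbeault and Schmeiser [8] derived system (3) below, assuming that the solution is a smooth density plus smoothly moving atoms. Chen, Li and Wang [7] analyzed limits of smooth solutions, whose atoms have mass exactly $8\pi$. They obtained the law of motion assuming a smooth diffuse part.
* **Measure data.** Bedrossian and Masmoudi [1] proved local well-posedness in the plane when all atoms are lighter than $8\pi$. This excludes the states produced by blow-up.
* **Vanishing cross-diffusion.** Jüngel, Leingang and Wang [14] justified the limit $\delta\to0$ for sublinear signal production, and otherwise for local-in-time smooth solutions.
* **Particles.** Mean-field limits for subcritical or critical mass are proved in [5, 9, 20]. Haškovec and Schmeiser [12] studied the limit after blow-up, and left propagation of chaos open for lack of a uniqueness theorem.

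### Results

Let $G$ be the Green function of $-\Delta+\alpha$ on $X$. Put $K=\nabla G$, with the convention $K(0)=0$. Let $\mathcal M$ be the set of finite nonnegative measures on $X$, with the narrow topology. Let $\mathcal M_*\subset\mathcal M$ consist of the measures all of whose atoms have mass at least $8\pi$. It contains every nonnegative $L^1$ function. Define
$$I_\phi(\mu)=\frac12\iint_{x\ne y}\big(\nabla\phi(x)-\nabla\phi(y)\big)\cdot K(x-y)\,d\mu(x)\,d\mu(y).$$

**Definition.** A *solution* is a curve $\mu\in C([0,\infty);\mathcal M)$ such that $\mu_t\in\mathcal M_*$ for almost every $t$, and
$$\langle\mu_t-\mu_0,\phi\rangle=\int_0^t\big(\langle\rho_s,\Delta\phi\rangle+I_\phi(\mu_s)\big)\,ds\qquad(\phi\in C_c^\infty(X),\ t\ge0), \tag{2}$$
where $\rho_s$ is the nonatomic part of $\mu_s$.

Thus atoms neither diffuse nor act on themselves. Without atoms, (2) is the usual symmetrized weak formulation of (1) with $\delta=0$.

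**Theorem A (global well-posedness).** *For every $\mu_0\in\mathcal M_*$ there is exactly one solution. It satisfies $\mu_t\in\mathcal M_*$ for all $t$. It depends narrowly continuously on $\mu_0$, locally uniformly in time.*

*There are times $0=T_0<T_1<\dots<T_L<T_{L+1}=\infty$, with $L$ bounded in terms of $X$, $\alpha$ and $\mu_0(X)$, such that on each interval $(T_i,T_{i+1})$*
$$\mu_t=\rho(x,t)\,dx+\sum_{j=1}^{N_i}m_j(t)\delta_{a_j(t)}.$$
*Here $a_j$ and $m_j$ are $C^1$. The density $\rho$ is continuous, including at the atoms, and is $C^{2,1}$ away from them. Moreover,*
$$\begin{aligned}
\partial_t\rho&=\Delta\rho-\operatorname{div}(\rho\,K*\mu)-\sum_j\dot m_j\delta_{a_j},\\
\dot m_j&=m_j\,\rho(a_j,t),\\
\dot a_j&=(K*\rho)(a_j)+\sum_{k\ne j}m_kK(a_j-a_k).
\end{aligned} \tag{3}$$

The uniqueness proof is local in time, so $\mu$ coincides with the classical solution until blow-up.

Call $K_k=\lambda_kK$ an *approximate kernel* if the functions $\lambda_k\ge0$ are even and Borel, $\limsup_k\sup\lambda_k\le1$, and $\lambda_k\to1$ locally uniformly on $X\setminus\{0\}$.

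**Theorem B (convergence of approximations).** *Let $\mu$ be the solution with datum $\mu_0\in\mathcal M_*$ of mass $M$. In each case below, assume $\mu^k_0\to\mu_0$ narrowly. Then the whole sequence $\mu^k_t$ converges narrowly to $\mu_t$, locally uniformly on $[0,\infty)$.*

*(a) $\mu^k=n_k\,dx$, where $n_k\ge0$ is the global solution, bounded locally in time, of*
$$\partial_tn_k=\Delta(n_k+\delta_kn_k^\gamma)-\lambda_k\operatorname{div}(n_k\,K*n_k).$$
*Here $\gamma>1$, $\delta_k\downarrow0$, the $\lambda_k\to1$ are constants, $n_k(0)\in L^1\cap L^\infty$, and $\sup_k\delta_k\int n_k(0)^\gamma<\infty$.*

*(b) $\partial_t\mu^k=\Delta\mu^k-\operatorname{div}(\mu^k\,K_k*\mu^k)$, where $K_k$ is an approximate kernel and each $K_k$ is bounded.*

*(c) With $K_k$ as in (b), $\mu^k_t=\frac Mk\sum_{i=1}^k\delta_{X^i_t}$, where*
$$dX^i_t=\frac Mk\sum_{j=1}^kK_k(X^i_t-X^j_t)\,dt+\sqrt2\,dW^i_t$$
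*and the $W^i$ are independent Brownian motions. In this case both convergences are in probability.*

The substitution $v=S+\delta n$ turns (1) into
$$\partial_tn=\Delta\big(n+\tfrac\delta2n^2\big)-(1+\alpha\delta)\operatorname{div}(n\,K*n).$$
So (a) contains the vanishing cross-diffusion limit. For the absence of blow-up in such equations, see [6, 13]. Case (b) contains the regularization of [8]. In (c), the cutoff may vanish arbitrarily fast or slowly with the number of particles. For exchangeable particles, (c) gives propagation of chaos at every time [19].

**Corollary C.** *(i) Consider (1) on a rectangle with Neumann conditions, as in the computations of [2], with a fixed bounded datum $n_0\ge0$. As $\delta\to0$ the solutions converge narrowly for all times. Atoms of the limit have mass at least $8\pi$ in the interior, $4\pi$ on an edge and $2\pi$ at a corner.*

*(ii) Let $X=\mathbb R^2$, $\alpha=0$ and $M>8\pi$. Suppose $\mu_0\in\mathcal M_*$ has center of mass $x_c$ and $V_0=\int|x-x_c|^2d\mu_0<\infty$. Then the largest atomic mass satisfies*
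$$M-m_{\max}(t)\le\frac{2\pi V_0}{(M-8\pi)\,t},$$
*and $\mu_t\to M\delta_{x_c}$ as $t\to\infty$.*

Regularizations that saturate the chemotactic sensitivity change the mobility of aggregates and select other continuations [8, 16, 21]. They are not covered here. Nor do we treat general bounded domains, or uniqueness for initial atoms lighter than $8\pi$.

### Method

Section 3 shows that an atom cannot dissolve, even at the borderline mass $8\pi$. Section 4 shows that the diffuse part instantly becomes bounded and Hölder continuous at the atoms. Section 5 uses this continuity to cancel a logarithmic divergence in the difference of two solutions, which gives uniqueness. Section 6 identifies the defect measure of the approximations.

Several tools are borrowed. Symmetrization and small-mass regularity go back to [18], and defect measures to [17]. The weight $(1-|x|^2)_+^2$ appears in [4], and two-particle test functions in [10]. Lemma 2 is a local virial argument of the kind used in [7, 8]. The use of scale-invariant norms follows [1, 11].

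## 2. Conventions

Constants $C,c>0$ depend only on $X$, $\alpha$ and a bound $M$ for the mass, unless indicated otherwise. On the torus, $|z|$ is the distance to $0$. We write $Q_R(x,t)=B_R(x)\times(t-R^2,t]$. We fix a smooth radial function $0\le\zeta\le1$, equal to $1$ on $B_1$ and supported in $B_2$, and put $\zeta_\ell=\zeta(\cdot/\ell)$.

Fix $r_*\le1/2$ such that balls of radius $2r_*$ are Euclidean. The odd kernel $K$ has the following standard properties.

* **(K1)** $|\nabla^iK(z)|\le C_i|z|^{-1-i}$. Consequently $|K(z)-K(z')|\le C|z-z'|/(|z||z'|)$.
* **(K2)** On $B_{r_*}$ we have $K=K_0+H$, where $K_0(z)=-z/(2\pi|z|^2)$, $H(0)=0$ and $|\nabla H(z)|\le C\log(1/|z|)$.
* **(K3)** $\operatorname{div}K=-\delta_0+h$, where $h\ge0$ and $h+|\nabla h|\le C/|z|$.

By (K1), the integrand of $I_\phi$ is bounded by $C\|D^2\phi\|_\infty$. Hence solutions conserve mass, (2) extends to $\phi\in C_b^2$, and
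$$|\langle\mu_t-\mu_s,\phi\rangle|\le C|t-s|\,\|D^2\phi\|_\infty. \tag{4}$$
Equation (2) also extends in the usual way to time-dependent test functions.

We use standard linear theory [15] for the heat operator with a locally bounded drift: the Dirichlet problem, the maximum principle, interior gradient and Schauder estimates, and the weak Harnack inequality.

## 3. The atoms of a solution

Throughout this section $\mu$ is an arbitrary solution.

**Lemma 1 (small-mass regularity).** *There is $\varepsilon_0>0$ with the following property. Suppose $R\le r_*$, $t_0\ge R^2$, and $\mu_t(B_R(x_0))\le\varepsilon\le\varepsilon_0$ for $t\in[t_0-R^2,t_0]$. Then on $Q_{R/2}(x_0,t_0)$ the measure $\mu$ has a $C^{2,1}$ density bounded by $C\varepsilon/R^2$.*

*Proof.* Rescale to $R=1$, which preserves (K1). Taking $\varepsilon_0<8\pi$, there are no atoms in $B_1(x_0)$ at almost every time. For $(x_1,t_1)\in Q_{7/8}(x_0,t_0)$ and $\ell\le1/32$, put
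$$\omega(\ell)=\sup_{t_1-\ell^2\le t\le t_1}\mu_t(B_\ell(x_1)).$$
Let $\Gamma$ be the heat kernel, $\theta\le1/4$ and $t_2\in[t_1-\theta^2\ell^2,t_1]$. Test (2) up to time $t_2$ with
$$\phi=(\theta\ell)^2\,\Gamma(x-x_1,t_2+\theta^2\ell^2-t)\,\xi(x,t),$$
where $\xi$ is a standard cutoff for $Q_{\ell/2}(x_1,t_1)\subset Q_\ell(x_1,t_1)$.

We have $\phi(\cdot,t_2)\ge c$ on $B_{\theta\ell}(x_1)$, and $|(\partial_t+\Delta)\phi|\le C\theta^2\ell^{-2}$. A pair of points contributes to $I_\phi$ only if one of them lies in $B_\ell(x_1)$. Distinguishing whether the other lies in $B_1(x_0)$ gives $|I_\phi|\le C_\theta(\varepsilon\ell^{-2}+\ell^{-1})\omega(\ell)$. Therefore
$$\omega(\theta\ell)\le\big(C\theta^2+C_\theta(\varepsilon+\ell)\big)\omega(\ell).$$
Choose $\theta$, and then $\varepsilon_0$ and an upper bound for $\ell$, so that the factor is at most $\theta^{3/2}$. Iteration gives $\omega(\ell)\le C\ell^{3/2}$, so $|K|*\mu\le C$ on $Q_{7/8}$.

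On that cylinder, $\partial_t\mu=\Delta\mu-\operatorname{div}(u\mu)$ with the bounded drift $u=K*\mu$. For any cutoff $\xi$ there, Duhamel's formula gives $\xi\mu=\Gamma*f_0+\nabla\Gamma*f_1$ in space-time, with $|f_0|+|f_1|\le C\mu\mathbf 1_{\operatorname{supp}\xi}$. Both kernels lie in $L^{5/4}$ on bounded time intervals. Five applications of Young's inequality on shrinking cylinders bound the density by $C\varepsilon$. One more use of the formula gives Hölder continuity. Then $u$ and $\operatorname{div}u$ are locally Hölder continuous, by (4) for the distant mass, and Schauder theory applies. ∎

**Lemma 2.** *$\mu_t\in\mathcal M_*$ for every $t>0$.*

*Proof.* Suppose $t_0>0$ and $m=\mu_{t_0}(\{0\})\in(0,8\pi)$. Fix a small $\theta<8\pi-m$. Choose $r$ such that $\mu_t(B_r)\le m+\theta$ for $t$ near $t_0$. For almost every such $t$, there is no atom in $B_r$.

For small $R$ and $t\in[t_0-\theta R^2,t_0]$, estimate (4) gives $\mu_t(B_{R/2})\ge m-C\theta$. Hence $\mu_t(B_r\setminus B_{R/2})\le C\theta$. Take $\psi\in C_c^\infty(B_1)$ with $0\le\psi\le1$ and $\psi=1-|x|^2$ on $B_{1/2}$. By (2) and (K2), on this time interval
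$$R^2\frac d{dt}\langle\mu_t,\psi(\cdot/R)\rangle=-4m+\frac{m^2}{2\pi}+O(\theta)+o(1)\qquad(R\to0).$$
For small $\theta$ and $R$, the right side is at most $-c_m<0$. Thus $\mu_{t_0-\theta R^2}(B_R)\ge m+c_m\theta$. Letting $R\to0$ contradicts narrow continuity. ∎

**Lemma 3 (persistence).** *Suppose $t_0\ge0$ and $\mu_{t_0}(\{x_0\})=m\ge8\pi$. For all $t>t_0$ close to $t_0$, the measure $\mu_t$ has an atom of mass at least $m$, at a point that tends to $x_0$ as $t\downarrow t_0$.*

*Proof.* Take $x_0=0$. Choose $r\le r_*/6$ with $\mu_{t_0}(\overline B_{3r})<m+1$. Then choose $\tau$ such that
$$\mu_t(B_{3r})\le m+1,\qquad\mu_t(B_{r/2})\ge m-1\qquad(t_0\le t\le t_0+\tau).$$
Let $\psi(x)=(1-|x|^2)_+^2$. For $R\le r/4$ define
$$F(t)=\max_{|a|\le r}\big\langle\mu_t,\psi((\cdot-a)/R)\big\rangle.$$
This function is continuous and $F(t_0)\ge m$. We claim that, whenever $F(t)>m-1$, its lower right Dini derivative satisfies
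$$R^2D_+F\ge-C(8\pi-F)_+-C_re^{-c_r/R^2}. \tag{5}$$

*Setup.* Fix such a time $t$ and a maximizer $a$. The ball $B_R(a)$ must meet $B_{r/2}$, so it lies in $B_r$. In particular the maximum is interior. For $s>t$ close to $t$, let $\nu$ be the image of $\mu_s|_{B_{3r}}$ under $x\mapsto(x-a)/R$. Set
$$P=\int\psi\,d\nu,\quad A=\nu(B_1),\quad A'=\nu(B_1^c),\quad J=\int_{B_1}|x|^2d\nu,\quad b=\int_{B_1}x(1-|x|^2)\,d\nu.$$
As $s\downarrow t$ we have $P\to F(t)$, and $b\to0$ by maximality. We may therefore assume $P>m-1$. Since $P=A-2J+\int_{B_1}|x|^4d\nu$,
$$A\ge P+J,\qquad P-J\le A-2J\le P,\qquad J\le2,\qquad A'\le2. \tag{6}$$
The atoms $m_i\delta_{x_i}$ of $\nu$ in $B_1$ satisfy $8\pi\le m_i\le F(s)$.

Test (2) with mollifications of $\psi((\cdot-a)/R)$. We have $\Delta\psi=-8(1-2|x|^2)$ in $B_1$, and $\Delta\psi\ge0$ near $\partial B_1$. Hence, in the time-integrated sense,
$$\pi R^2\frac{dP}{ds}\ge-8\pi(A-2J)+8\pi\sum_im_i(1-2|x_i|^2)+\iint_{x\ne y}k\,d\nu\,d\nu+\pi\mathcal R. \tag{7}$$
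Here
$$k(x,y)=\frac{\big(x(1-|x|^2)_+-y(1-|y|^2)_+\big)\cdot(x-y)}{|x-y|^2},$$
and $\mathcal R$ collects the contributions of $H$ and of the mass outside $B_{3r}$.

*Pairs inside $B_1$.* For such pairs,
$$k=1-\frac{|x|^2+|y|^2}2-\frac{(|x|^2-|y|^2)^2}{2|x-y|^2}\ge1-|x|^2-|y|^2-x\cdot y.$$
On the diagonal the last expression is at most $1-2|x|^2$. Also $|\int_{B_1}x\,d\nu|\le J+|b|$. So these pairs contribute at least
$$A(A-2J)-(J+|b|)^2-\sum_im_i^2(1-2|x_i|^2).$$

*Pairs with $|x|<1\le|y|$.* In complex notation, using $1-|x|^2\le2|x-y|$,
$$k=(1-|x|^2)\operatorname{Re}\Big(-\frac xy+\frac{x^2}{y(x-y)}\Big)\ge-(1-|x|^2)\operatorname{Re}\frac xy-2|x|^2.$$
Counting both orders, these pairs contribute at least $-2A'(|b|+2J)$.

*Combination.* It follows from (7) that
$$\pi R^2\frac{dP}{ds}\ge(A-8\pi)(A-2J)-\sum_im_i(m_i-8\pi)(1-2|x_i|^2)-J^2-4A'J-C|b|+\pi\mathcal R.$$
By (6), the first term is at least $(P-8\pi)P+J\min(P,8\pi)-J^2$. Since $1-2|x|^2\le\psi(x)$, the sum is at most $(F(s)-8\pi)_+P$. Finally, $\min(P,8\pi)-2J-4A'\ge24-12$. Therefore
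$$\pi R^2\frac{dP}{ds}\ge(P-8\pi)P-(F(s)-8\pi)_+P+12J-C|b|+\pi\mathcal R. \tag{8}$$

*The remainder.* In the original variables,
$$\mathcal R=-4\int_{B_R(a)}\Big(1-\frac{|x-a|^2}{R^2}\Big)(x-a)\cdot V(x)\,d\mu_s,\qquad V=H*(\mu_s|_{B_{3r}})+K*(\mu_s|_{B_{3r}^c}).$$
By (K1) and (K2), $V$ is bounded and log-Lipschitz on $B_r$. Subtracting $V(a)$ gives
$$|\mathcal R|\le C_r|b|+C_r\int_{B_R(a)}|x-a|^2\log\frac1{|x-a|}\,d\mu_s\le C_r|b|+J+C_r'e^{-c_r/R^2}.$$
For the last step, split the integral according to whether $C_r\log(1/|x-a|)\le R^{-2}$. Insert this in (8), use $F(s)\ge P$ with equality at $s=t$, and let $s\downarrow t$. This proves (5).

*Conclusion.* Since $m\ge8\pi$, Gronwall's lemma gives
$$m-F(t)\le C_r\exp\Big(\frac{C(t-t_0)-c_r}{R^2}\Big)$$
as long as $F>m-1$. Decrease $\tau$, independently of $R$, so that $C\tau\le c_r/2$. For small $R$ the estimate then holds on all of $[t_0,t_0+\tau]$. Letting $R\to0$ produces an atom of mass at least $m$ in $\overline B_r$. By narrow continuity, its position tends to $0$ as $t\downarrow t_0$. ∎

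Let $0<\varepsilon<1$. We call $\mu$ **$\varepsilon$-tame** on $[t_0,t_0+\tau]$ if there are $r\le r_*/10$ and a fixed $N\ge0$ such that $\tau\le\varepsilon^2r^2$ and, throughout the interval,
$$\mu_t=\rho_t+\sum_{j=1}^Nm_j(t)\delta_{a_j(t)},\qquad m_j(t)\ge8\pi,\qquad\sup_x\rho_t(B_r(x))\le\varepsilon,$$
$$|a_j(t)-a_j(t_0)|\le r,\qquad|a_j(t_0)-a_k(t_0)|\ge10r\quad(j\ne k).$$

**Proposition 4.** *Let $\mu_0\in\mathcal M_*$ and $0<\varepsilon<1$.*

*(i) The total atomic mass $\sigma(t)$ and the largest atomic mass $m_{\max}(t)$ are nondecreasing.*

*(ii) For every $t_0\ge0$, $\mu$ is $\varepsilon$-tame on $[t_0,t_0+\tau]$ for small $\tau$, with $r$ depending only on $\varepsilon$ and $\mu_{t_0}$.*

*(iii) With at most $C(M,\varepsilon)$ exceptions, every $t_0>0$ is interior to an interval on which $\mu$ is $\varepsilon$-tame.*

*Proof.* By Lemma 2, the number $N(t)$ of atoms is at most $M/8\pi$. Let $m_i\delta_{x_i}$ be the atoms of $\mu_{t_0}$. By narrow continuity, all atoms of $\mu_t$ approach the set $\{x_i\}$ as $t\to t_0$. Every sequence $t\to t_0$ has a subsequence along which
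$$\mu_t-\rho_t\to\sum_im_i^*\delta_{x_i},\qquad\rho_t\to\rho_{t_0}+\sum_i(m_i-m_i^*)\delta_{x_i},\qquad0\le m_i^*\le m_i.$$
Along this subsequence,
$$\limsup\,\sup_x\rho_t(B_r(x))\le\sup_x\rho_{t_0}(B_{2r}(x))+\sum_i(m_i-m_i^*). \tag{9}$$
The first term on the right tends to $0$ with $r$, because $\rho_{t_0}$ is finite and nonatomic.

In particular, $\sigma$ and $m_{\max}$ are upper semicontinuous. By Lemma 3, neither falls below its value at $t_0$ immediately after $t_0$. A function with these two properties at every $t_0$ is nondecreasing, which proves (i).

As $t\downarrow t_0$, Lemma 3 gives $m_i^*=m_i$ and exactly one atom near each $x_i$. With (9), this proves (ii).

There are at most $2M/\varepsilon$ times at which $\sigma$ jumps by at least $\varepsilon/2$. At any other $t_0>0$ we have $\sum_i(m_i-m_i^*)<\varepsilon/2$. So for $t$ near $t_0$ there is at least one atom near each $x_i$. Between the exceptional times, $N$ is therefore lower semicontinuous and locally constant to the right, hence nonincreasing. It has at most $M/8\pi$ jumps on each such interval. Near any remaining time there is exactly one atom near each $x_i$, and (9) gives (iii). ∎

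## 4. Regularity up to the atoms

**Proposition 5.** *There are $\varepsilon_1>0$ and $\beta\in(0,1)$ such that the following holds. Suppose $\mu$ is $\varepsilon$-tame on $[0,\tau]$, with $\varepsilon\le\varepsilon_1$. Then on $(0,\tau]$ it has the regularity stated in Theorem A and satisfies (3). Moreover,*
$$|a_j(t)-a_j(s)|\le C\varepsilon|t-s|^{1/2}, \tag{10}$$
$$\|\rho_t\|_\infty\le C\varepsilon/t,\qquad\|K*\rho_t\|_\infty\le C\varepsilon/\sqrt t, \tag{11}$$
$$|\rho(x,t)-\rho(a_j,t)|\le\frac{C\varepsilon}t\Big(\frac{|x-a_j|}{\sqrt t}\Big)^\beta, \tag{12}$$
$$|K*\rho_t(x)-K*\rho_t(a_j)|\le\frac{C\varepsilon}t|x-a_j|\qquad\text{if }|x-a_j|\le\sqrt t. \tag{13}$$
*The constants do not depend on $\varepsilon$, $r$ or $\tau$.*

*Proof.* We repeatedly use $1/r\le\varepsilon/\sqrt\tau$.

**Step 1: motion of the atoms.** Let $\ell=|t-s|^{1/2}$. Let $\phi$ be supported in $B_{2\ell}(a_j(s))$, with $|\nabla^i\phi|\le C\ell^{1-i}$ for $i\le2$. At each time, the off-diagonal pairs in $B_r(a_j(s))$ have total mass at most $2M\varepsilon$. So the integrand in (2) is at most $C\varepsilon/\ell+C/r\le C\varepsilon/\ell$ in absolute value. Hence
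$$|m_j(t)\phi(a_j(t))-m_j(s)\phi(a_j(s))|\le C\varepsilon\ell.$$
Taking $\phi=\ell\zeta_{\ell/2}(x-a_j(s))$ shows that $|a_j(t)-a_j(s)|\le\ell$. Taking the components of $(x-a_j(s))\zeta_\ell(x-a_j(s))$ then gives (10).

**Step 2: a regularized distance.** Put
$$d(x,t)=\min_j|x-a_j(t)|,\qquad U=\sum_jm_jK(\cdot-a_j),\qquad u=U+K*\rho,$$
with $d=\infty$ if $N=0$. Let $\ell=\min(d,\sqrt t)>0$. By (10), the cylinder $Q_{\ell/2}(x,t)$ contains no atom. Lemma 1 gives the first of the bounds
$$\rho\le C\varepsilon/\ell^2,\qquad|\cdot|^{-1}*\rho\le C\varepsilon/\ell. \tag{14}$$
The second follows by splitting the integral at distances $\ell/4$ and $r$. Away from the atoms, (K3) gives
$$\mathcal L\rho:=(\partial_t-\Delta+u\cdot\nabla)\rho=\rho^2-\rho\,(h*\mu)\le\rho^2. \tag{15}$$

Work near one curve $a=a_j$, in the region $0<d\le4\sqrt\tau$. Write $\kappa=m_j/2\pi\ge4$. There,
$$U=-\kappa\,\frac{x-a}{d^2}+O(\varepsilon/d).$$
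By (10), $d$ is Lipschitz for the parabolic metric. Take a Whitney partition of unity $\xi_i$, subordinate to parabolic balls with centers $(x_i,t_i)$ and radii $d(x_i,t_i)/10$. Define $\hat d=\sum_i\xi_i\,|x-a(t_i)|$.

On the $i$-th ball, (10) shows that $f_i=|x-a(t_i)|-d$ satisfies $|\nabla^kf_i|\le C\varepsilon d^{1-k}$ for $k\le2$. Since $\hat d-d=\sum\xi_if_i$ and $\partial_t\hat d=\sum f_i\,\partial_t\xi_i$, we obtain
$$\hat d/d,\ \ |\nabla\hat d|,\ \ \hat d\Delta\hat d=1+O(\varepsilon),\qquad\hat d\,\partial_t\hat d=O(\varepsilon),\qquad\hat d\,U\cdot\nabla\hat d=-\kappa+O(\varepsilon). \tag{16}$$
Together with (14), this gives, for $d\le\sqrt t$ and $|\vartheta|\le3$,
$$\mathcal L\hat d^{\,\vartheta}=-\vartheta\big(\vartheta+\kappa+O(\varepsilon)\big)\hat d^{\,\vartheta-2}. \tag{17}$$
In particular, $\hat d^{-3}$ is a strict supersolution. It blows up faster at the curve than the bound (14) for $\rho$.

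**Step 3: boundedness.** Let $\mathcal O=\{0<\hat d<\sqrt t/2\}$. There $\mathcal L\rho\le\hat d^{-2}\rho$, by (14) and (15). For $\eta>0$ let $\Psi=t^{-3/4}\hat d^{-1/2}+\eta\hat d^{-3}$. By (17), and since $\frac74-\frac3{16}>\frac32$, we have $\mathcal L\Psi\ge\frac32\hat d^{-2}\Psi$ in $\mathcal O$.

The ratio $\rho/\Psi$ tends uniformly to $0$ as $d\to0$. Suppose it had a positive maximum $\Lambda$ in $\mathcal O$. At that point,
$$0\le\mathcal L(\rho-\Lambda\Psi)\le\hat d^{-2}\big(\rho-\tfrac32\Lambda\Psi\big)<0,$$
which is impossible. On $\{\hat d=\sqrt t/2\}$ the ratio is at most $C\varepsilon$. Letting $\eta\to0$ gives $\rho\le C\varepsilon t^{-3/4}\hat d^{-1/2}$ in $\mathcal O$.

Consequently $\mathcal L\rho\le C\varepsilon t^{-3/2}/\hat d$. In $\mathcal O$, the function $\Psi_1=t^{-1}-t^{-3/2}\hat d$ satisfies $\Psi_1\ge1/(2t)$ and $\mathcal L\Psi_1\ge4t^{-3/2}/\hat d$. Comparing $\rho$ with $C\varepsilon\Psi_1+\eta\hat d^{-3}$ and letting $\eta\to0$ gives $\rho\le C\varepsilon/t$ in $\mathcal O$. Outside these regions the same bound is (14). Splitting the convolution at distances $\sqrt t$ and $r$ completes the proof of (11).

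**Step 4: continuity.** Fix $t_1>0$ and $\ell\le\sqrt{t_1}/2$. Let $\omega(\ell)$ be the oscillation of $\rho$ on $Q_\ell(a(t_1),t_1)$ with the curve removed. By (11), (15) and (K3), $|\mathcal L\rho|\le e/\hat d$ there, where $e=C\varepsilon t_1^{-3/2}$. By (17), both
$$v_1=\rho-\inf\rho+e(2\ell-\hat d),\qquad v_2=\sup\rho-\rho+e(2\ell-\hat d)$$
are nonnegative supersolutions, and $v_1+v_2\ge\omega(\ell)$.

Rescale the cylinder to $B_1\times(-1,0]$. The curve stays in $B_{1/8}$, and the drift is bounded outside $B_{1/4}$. One of the two functions, call it $v$, is at least $\omega(\ell)/2$ on half of $\{\frac38<|x|<\frac58\}\times(-\frac78,-\frac34)$. The weak Harnack inequality gives $v\ge c\,\omega(\ell)$ on $\partial B_{1/2}\times[-\frac12,0]$.

In $B_{1/2}\times[-\frac12,0]$, the function $\hat d^2+t+\frac16$ is a subsolution by (17). It is at most $1$, and it is nonpositive at $t=-\frac12$. Therefore
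$$v\ge c\,\omega(\ell)\big(\hat d^2+t+\tfrac16\big)-\eta\hat d^{-3}\qquad\text{for all }\eta>0.$$
So $v\ge c\,\omega(\ell)/10$ on $Q_{1/4}$. In the original variables,
$$\omega(\ell/4)\le(1-c/10)\,\omega(\ell)+2e\ell.$$
Iteration gives $\omega(\ell)\le C\varepsilon t_1^{-1}(\ell/\sqrt{t_1})^\beta$. Since $t_1$ is arbitrary, $\rho$ extends continuously to the curve, and (12) holds.

**Step 5: proof of (13).** Write $\rho=\rho(a,t)\chi+\tilde\rho$, with $\chi=\zeta_{\sqrt t}(\cdot-a)$. The first term satisfies (13) because $\|K*\nabla\chi\|_\infty\le C$. For the second, (K1) gives
$$|K*\tilde\rho(x)-K*\tilde\rho(a)|\le C|x-a|\int\frac{|\tilde\rho(y)|}{|y-x||y-a|}\,dy.$$
By (11) and (12), the integral over $B_{2\sqrt t}(a)$ is at most $C\varepsilon/t$. The rest is at most $C\varepsilon/t+C/r^2\le C\varepsilon/t$.

**Step 6: the point dynamics.** For $t>0$, the functions $m_j$ and $u_j=(K*\mu_t)(a_j)$ are now continuous. Also $I_\phi(\mu)=\int\nabla\phi\cdot(K*\mu)\,d\mu$, with absolute convergence. The errors below are locally uniform in positive time.

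Test with $(x-a_j(s))\zeta_\ell(x-a_j(s))$, where $\ell=|t-s|^{1/2}$. This gives
$$m_j(t)\big(a_j(t)-a_j(s)\big)=\int_s^tm_ju_j+O(\ell^3),$$
so $\dot a_j=u_j$. Next test with $\phi=\zeta_\ell(x-a_j(t))$, where now $\ell$ is independent of $s$ and $t$:
$$m_j(t)-m_j(s)=\int_s^t\!\!\int\rho\,\big(\Delta\phi+m_jK_0(x-a_j)\cdot\nabla\phi\big)+O(\ell).$$
We have $\int\Delta\zeta_\ell=0$ and $\int K_0\cdot\nabla\zeta_\ell=1$, and both integrands are bounded in $L^1$. Letting $\ell\to0$, continuity of $\rho$ gives $\dot m_j=m_j\rho(a_j,t)$. Subtracting the atoms from (2) gives the first equation of (3). ∎

Proposition 4(iii) and Proposition 5 prove the structural part of Theorem A.

## 5. Uniqueness

Let $\mu$ and $\bar\mu$ be solutions with the same datum in $\mathcal M_*$. By continuity and Lemma 2, it suffices to show that they agree for a short time. By Proposition 4(ii), we may assume that both are $\varepsilon$-tame on $[0,\tau]$, with the same $r$ and with $a_j(0)=\bar a_j(0)$. The number $\varepsilon\le\varepsilon_1$ will be chosen at the end.

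Fix $p>\max(4,2/\beta)$ and define $b_*$ by $1/b_*=\frac12+\frac1{2p}$. Primes denote conjugate exponents. Put $w=\rho-\bar\rho$ and
$$Z_w=\sup_{0<t\le\tau}\ \max_{b\in\{p,b_*\}}t^{1/b}\|w_t\|_{b'},\qquad Z_m=\sup_{t,j}|m_j-\bar m_j|,\qquad Z_a=\sup_{t,j}\frac{|a_j-\bar a_j|}{\sqrt t}.$$
By (10) and (11), $Z=Z_w+Z_m+Z_a$ is finite. We shall prove that $Z\le C\varepsilon^{1/p}Z$.

Since $b_*<2<p$, we can split $K$ at $|z|=\sqrt t$ and use Hölder's inequality. This gives the first of the bounds
$$\|K*w_t\|_\infty\le CZ_w/\sqrt t,\qquad\|\bar\rho_t\|_{p'}\le C(\varepsilon/t)^{1/p}. \tag{18}$$
The second follows from (11). By (K1), the fields $E_j=m_jK(\cdot-a_j)-\bar m_jK(\cdot-\bar a_j)$ satisfy
$$|E_j|\le\frac{CZ}{|x-a_j|}\Big(1+\frac{\sqrt t}{|x-\bar a_j|}\Big). \tag{19}$$

**Step 1: positions and masses.** By (3), (13), (18) and the separation of the atoms,
$$|\dot a_j-\dot{\bar a}_j|\le\frac{CZ_w}{\sqrt t}+\frac{C\varepsilon}t|a_j-\bar a_j|+\frac{CZ}r\le\frac{C(Z_w+\varepsilon Z)}{\sqrt t}.$$
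For $T\le\tau$, test (2) with $\xi=\zeta_{\sqrt T}(\cdot-a_j(0))$:
$$(m_j-\bar m_j)(T)=-\langle w_T,\xi\rangle+\int_0^T\!\!\int\big(w\Delta\xi+(wu+\bar\rho(u-\bar u))\cdot\nabla\xi\big).$$
On the support of $\nabla\xi$ we have $|u|\le C/\sqrt t$ and $|u-\bar u|\le CZ/\sqrt t$. Also $\|\nabla^i\xi\|_p\le CT^{1/p-i/2}$. Applying Hölder's inequality and integrating in time gives
$$Z_a+Z_m\le CZ_w+C\varepsilon^{1/p}Z. \tag{20}$$

**Step 2: the equation for $w$.** For each $j$ write
$$\bar\rho=c_j\chi_j+\tilde\rho_j,\qquad c_j=\bar\rho(\bar a_j,t),\qquad\chi_j=\zeta_{\sqrt t}(\cdot-\bar a_j).$$
By (K3),
$$\operatorname{div}(\chi_jE_j)=\bar m_j\delta_{\bar a_j}-m_j\delta_{a_j}+e_j,\qquad e_j=\nabla\chi_j\cdot E_j+\chi_j\big(m_jh(\cdot-a_j)-\bar m_jh(\cdot-\bar a_j)\big).$$
Subtract the equations (3) for $\rho$ and $\bar\rho$. The sink $\bar m_jc_j\delta_{\bar a_j}$ of $\bar\rho$ cancels exactly against the Dirac mass at $\bar a_j$ in $c_j\operatorname{div}(\chi_jE_j)$. Let $d$ and $U$ be those of $\mu$. On $\{d>0\}$ we obtain
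$$\partial_tw=\Delta w-\operatorname{div}(Uw+f)-\sum_jc_je_j,\qquad f=w\,K*\rho+\bar\rho\,K*w+\sum_j\tilde\rho_jE_j. \tag{21}$$

We claim that
$$\|f_t\|_{p'}\le C\varepsilon^{1/p}Z\,t^{-1/2-1/p}.$$
For the first two terms of $f$, and for $\tilde\rho_jE_j$ outside $B_{2\sqrt t}(\bar a_j)$, this follows from (11), (18) and (19). Inside that ball, (12) and (19) give
$$|\tilde\rho_jE_j|\le C\varepsilon Z\,t^{-(1+\beta)/2}\big(|x-a_j|^{\beta-2}+|x-\bar a_j|^{\beta-2}\big).$$
The claim follows because $(2-\beta)p'<2$.

Next, (19) and (K3) give $\|e_j\|_1\le CZ$, and $c_j\le C\varepsilon/t$ by (11). If $\phi(a_j)=0$, Morrey's inequality gives $|\phi|\le Ct^{1/2-1/p}\|\nabla\phi\|_p$ on the support of $e_j$. So every Lipschitz function $\phi$ that vanishes at the points $a_j(t)$ satisfies
$$\Big|\int f\cdot\nabla\phi-\sum_jc_j\int e_j\phi\Big|\le C\varepsilon^{1/p}Z\,t^{-1/2-1/p}\|\nabla\phi\|_p. \tag{22}$$

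**Step 3: the dual problem.** Fix $T\le\tau$ and $g\in L^1\cap L^\infty$. For small $\eta>0$, solve
$$\partial_t\phi+\Delta\phi+U\cdot\nabla\phi=0\quad\text{in }\{d>\eta,\ 0<t<T\},\qquad\phi(T)=g,$$
with zero lateral boundary values. The boundary circles move in a $C^1$ way for $t>0$. For $g\ge0$ the solutions increase as $\eta\downarrow0$. Their limit defines a linear map $g\mapsto\phi$, and $\phi$ is a classical solution on $\{d>0\}$.

Since $\operatorname{div}U\ge0$ on $\{d>0\}$, the drift has a favorable sign in every $L^b$ energy estimate. Nash's argument therefore applies as for the heat equation, uniformly in $\eta$. It gives
$$\|\phi(T-s)\|_{b_2}\le Cs^{1/b_2-1/b_1}\|g\|_{b_1}\quad(1\le b_1\le b_2\le\infty),\qquad2\int_0^t\|\nabla\phi\|_2^2\le\|\phi(t)\|_2^2.$$
Let $S_s=X\times(T-s,T-s/2)$ for $0<s\le T$. It follows that
$$\|\nabla\phi\|_{L^2(S_s)}\le Cs^{1/2-1/b}\|g\|_b\qquad(1\le b\le2). \tag{23}$$

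For a Lipschitz bound, put $t_1=T-s/4$ and $A=Cs^{-1/b}\|g\|_b$, so that $|\phi|\le A$ for $t\le t_1$. Let $\Psi=\hat d/\sqrt{t_1-t}$. Where $\Psi<1$, (16) gives
$$(\partial_t+\Delta+U\cdot\nabla)\Psi\le\frac{\frac12+1-\kappa+C\varepsilon}{\hat d\sqrt{t_1-t}}<0.$$
Comparison for each $\eta$ gives $|\phi|\le A\Psi$ there. Thus $|\phi|\le CA\min(1,d/\sqrt s)$ for $t\le T-s/3$. Apply the interior gradient estimate on cylinders of radius $\ell=\frac1{10}\min(d,\sqrt s)$, on which $|U|\le C/\ell$. We obtain
$$\|\nabla\phi\|_{L^\infty(S_s)}\le Cs^{-1/2-1/b}\|g\|_b\qquad(1\le b\le\infty). \tag{24}$$
Riesz–Thorin interpolation between (23) and (24) gives
$$\|\nabla\phi\|_{L^p(S_s)}\le Cs^{2/p-1/2-1/b}\|g\|_b\qquad(1\le b\le p). \tag{25}$$

**Step 4: conclusion.** Take $g$ smooth and compactly supported away from the points $a_j(T)$. We test (21) with $\phi$ on compact subintervals of $(0,T)$. To justify this, cut $\phi$ off within distance $\eta$ of the curves, and also at infinity if $X=\mathbb R^2$. Since $w$ and $\nabla\phi$ are bounded, $|\phi|\le Cd$ and $|U|\le C/d$, the cutoff errors involving $w$ near the curves are $O(\eta)$. The other errors vanish because $w$, $f$ and $e_j$ are integrable.

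As $t\uparrow T$, we have $\langle w_t,\phi_t\rangle\to\langle w_T,g\rangle$. As $t\downarrow0$, the functions $\phi_t$ are uniformly bounded and uniformly Lipschitz, and they vanish at $a_j(t)$. Hence
$$\langle w_t,\phi_t\rangle=\langle\mu_t-\bar\mu_t,\phi_t\rangle+\sum_j\bar m_j\phi_t(\bar a_j)\to0.$$

Because $p>4$, the $L^{p'}$ norm of $t^{-1/2-1/p}$ on $(T-s,T-s/2)$ is at most $CT^{-1/2-1/p}s^{1-1/p}$, including when $s=T$. For $b\in\{p,b_*\}$, estimates (22) and (25) now give
$$|\langle w_T,g\rangle|\le C\varepsilon^{1/p}Z\,T^{-1/2-1/p}\sum_{i\ge0}(2^{-i}T)^{1/2+1/p-1/b}\,\|g\|_b\le C\varepsilon^{1/p}Z\,T^{-1/b}\|g\|_b.$$
The series converges because $1/b<\frac12+\frac1p$. Thus $Z_w\le C\varepsilon^{1/p}Z$, and (20) gives $Z\le C\varepsilon^{1/p}Z$. For small $\varepsilon$ this forces $Z=0$, which proves uniqueness. ∎

## 6. Existence and convergence

**Proposition 6.** *Let $K_k$ be an approximate kernel, and define $I^k_\phi$ with $K_k$ in place of $K$. Let $\mu^k\in C([0,\infty);\mathcal M)$ have time-independent mass, with $\mu_0^k\to\mu_0\in\mathcal M$. Let $\Pi^k\ge0$ be bounded in $L^\infty_tL^1_x$. Assume that for each $\phi\in C_c^\infty$,*
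$$\langle\mu^k_t-\mu^k_0,\phi\rangle-\int_0^t\big(\langle\mu^k_s+\Pi^k_s,\Delta\phi\rangle+I^k_\phi(\mu^k_s)\big)\,ds\to0 \tag{26}$$
*locally uniformly in $t$. Then, along a subsequence, $\mu^k\to\mu$ narrowly and locally uniformly in time, and $\Pi^k\,dx\,dt\to\Pi$ vaguely. If $\Pi$ is concentrated on*
$$\mathcal A=\{(x,t):\mu_t(\{x\})>0\},$$
*then $\mu$ is a solution.*

*Proof.* The integrand in (26) is bounded by $C\|D^2\phi\|_\infty$. The Arzelà–Ascoli theorem gives a vague limit $\mu$, locally uniformly in time, which satisfies (4). So $\mu$ conserves mass, and the convergence is narrow.

*The defect measure.* Following [17], split $I^k_\phi$ with the cutoff $\zeta_\ell(x-y)$. As $k\to\infty$ and then $\ell\to0$, the far part tends to $I_\phi(\mu)$. Up to $O(\ell)$, the near part is $D^2\phi$ integrated against the matrix measure
$$-\frac1{4\pi}\Big(\int_{y\ne x}(\zeta_\ell\lambda_k)(x-y)\frac{(x-y)\otimes(x-y)}{|x-y|^2}\,d\mu^k_t(y)\Big)d\mu^k_t(x)\,dt.$$
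Along subsequences, these measures have an iterated limit $\nu$. It is negative semidefinite and satisfies
$$-\operatorname{tr}\nu\le\frac1{4\pi}\mu_t(\{x\})\,d\mu_t(x)\,dt.$$
The time marginal of $\Pi$ is at most $C\,dt$, and $\Pi$ is concentrated on $\mathcal A$. Disintegrating in time shows that $\Pi\ll\mu_t\,dt$. Hence $\nu+\Pi\,\mathrm{Id}=\Sigma\,\mu_t\,dt$, where $\Sigma$ is a locally integrable symmetric matrix field that vanishes off $\mathcal A$. We have
$$\frac d{dt}\langle\mu_t,\phi\rangle=\int(\mathrm{Id}+\Sigma):D^2\phi\,d\mu_t+I_\phi(\mu_t),\qquad\operatorname{tr}\Sigma\ge-\frac{\mu_t(\{x\})}{4\pi}. \tag{27}$$

*Identification of $\Sigma$.* By the product rule, (27) gives an equation for $\mu_t\otimes\mu_t$, in which the right side of (27) acts on each variable in turn. This holds first for tensor products, and then by density for all smooth compactly supported test functions. Use
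$$\Phi_\ell(x,y,t)=\tfrac12\,\xi(x,t)\,\zeta_\ell(x-y)\,A(x-y)\cdot(x-y),$$
where $\xi\in C_c^\infty(X\times(0,\infty))$ and $A$ is a symmetric matrix.

As $\ell\to0$, both $\partial_t\Phi_\ell$ and $\nabla\Phi_\ell$ tend uniformly to zero. The Hessians $D_x^2\Phi_\ell$ and $D_y^2\Phi_\ell$ stay bounded and converge pointwise to $\xi A\,\mathbf 1_{x=y}$. The interaction integrands, such as
$$\big(\nabla_x\Phi_\ell(x,y)-\nabla_x\Phi_\ell(z,y)\big)\cdot K(x-z),$$
are therefore bounded and tend pointwise to zero. By dominated convergence,
$$\iint\xi\,\mu_t(\{x\})\,A:(\mathrm{Id}+\Sigma)\,d\mu_t\,dt=0.$$
Hence $\Sigma=-\mathrm{Id}$ almost everywhere on $\mathcal A$. The equation in (27) becomes (2). The trace bound becomes $\mu_t(\{x\})\ge8\pi$ for every atom, at almost every time. ∎

**Existence, and proof of Theorem B(b).** In case (b), the left side of (26) vanishes with $\Pi^k=0$. For the smooth kernels $K_k=(1-\zeta_{1/k})K$, the equation in (b) has a global solution for every finite measure [19]. Proposition 6 therefore gives existence. For any sequence as in (b), every subsequence has a further subsequence converging to a solution with datum $\mu_0$. By uniqueness, the whole sequence converges.

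**Continuous dependence.** Let $\mu_0^k\to\mu_0$ in $\mathcal M_*$, and fix a metric for the narrow topology. By (b), the solution with datum $\mu_0^k$ is within $1/k$, on $[0,k]$, of a regularized solution with the same datum and cutoff length at most $1/k$. By (b) again, these regularized solutions converge to the solution with datum $\mu_0$. This completes the proof of Theorem A. ∎

**Proof of Theorem B(c).** Take $\Pi^k=0$. By Itô's formula and the oddness of $K_k$, the left side of (26) is a martingale with quadratic variation at most $2M^2t\|\nabla\phi\|_\infty^2/k$.

Put all the systems on one probability space. By Doob's inequality, every subsequence has a further subsequence along which, almost surely, $\mu_0^k\to\mu_0$ and (26) holds for a countable $C^2$-dense family of test functions. The left side of (26) is bounded by $C(1+t)\|\phi\|_{C^2}$, so (26) then holds for all test functions. Proposition 6 and uniqueness give almost sure convergence to $\mu$ along this subsequence. Hence the whole sequence converges in probability. ∎

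**Proof of Theorem B(a).** The left side of (26) vanishes with $\Pi^k=\delta_kn_k^\gamma$. We must check that $\Pi^k$ is bounded in $L^\infty_tL^1_x$ and that its limit is concentrated on $\mathcal A$. We drop the index $k$, and let constants depend on $\gamma$ and on the initial bound.

Multiply the equation by $\gamma n^{\gamma-1}$ and use (K3):
$$\frac d{dt}\int n^\gamma+c\,\delta D\le C\int n^{\gamma+1},\qquad D=\int|\nabla n^{\gamma-1/2}|^2.$$
Tile $X$ by parallelograms $Q$ of fixed shape and diameter $\ell$. Let $m_Q$ be the mass in $Q$, and $D_Q$ the part of $D$ coming from $Q$. For $s>1$, the Gagliardo–Nirenberg inequality gives
$$\int_Qn^s\le Cm_QD_Q^{(s-1)/(2\gamma-1)}+Cm_Q^s\,\ell^{2-2s}. \tag{28}$$
Set $\theta=\frac{\gamma-1}{2\gamma-1}<\frac12$, $E=\delta^{1/\theta}D$ and $Y=\delta\int n^\gamma$. Summing (28) for a fixed $\ell$, with $s=\gamma$ and $s=\gamma+1$, gives
$$Y\le C(E^\theta+1),\qquad\delta^{1/\theta-2}\,\dot Y+cE\le C(E^{1-\theta}+1).$$
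So $Y$ decreases whenever it is large. It follows that $Y\le C$ and $\int_0^TE\,dt\le C(1+T)$, uniformly in $k$.

Now let $\eta>0$, and let $\mathcal C$ be a compact subset of the open set
$$\mathcal U_\eta=\{(x,t):0<t<T,\ \mu_t(\{x\})<\eta\}.$$
For some small $\ell$ and all large $k$, we have $\mu^k_t(\overline B_\ell(x))\le\eta$ for every $(x,t)\in\mathcal C$. Otherwise, a limit point in $\mathcal C$ would carry an atom of mass at least $\eta$.

Sum (28), with $s=\gamma$, over the cells with $m_Q\le\eta$. Hölder's inequality gives
$$\sum_{m_Q\le\eta}\delta\int_Qn^\gamma\le C\Big(\sum_{m_Q\le\eta}m_Q^{1/(1-\theta)}\Big)^{1-\theta}E^\theta+C_\ell\delta\le C\eta^\theta E^\theta+C_\ell\delta.$$
Thus $\limsup_k\iint_{\mathcal C}\Pi^k\le C_T\eta^\theta$ for every such $\mathcal C$. Hence $\Pi(\mathcal U_\eta)\le C_T\eta^\theta$. Letting $\eta\to0$ shows that $\Pi$ is concentrated on $\mathcal A$. Proposition 6 and uniqueness finish the proof. ∎

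**Proof of Corollary C.** (i) Even reflection turns the Neumann problem into (1) on a torus made of four copies of the rectangle. Apply Theorem B(a), fold the torus back onto the rectangle, and divide by $4$. Interior, edge and corner points have $4$, $2$ and $1$ preimages respectively, which gives the three thresholds.

(ii) By truncation, (2) holds for test functions with bounded Hessian. So the center of mass is conserved, and
$$\frac d{dt}\int|x-x_c|^2d\mu_t=4\Big(M-\sum_jm_j\Big)-\frac1{2\pi}\Big(M^2-\sum_jm_j^2\Big)\le-\frac{M-8\pi}{2\pi}\,(M-m_{\max}).$$
Integrate in time and use that $m_{\max}$ is nondecreasing. This gives the stated bound. The second moment is bounded and the remaining mass tends to zero, so the position of the largest atom tends to $x_c$. ∎
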